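\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\title{Collapsing Calabi-Yau metrics on fibrations\\ with conical singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\dy}{\sqrt{-1}\,\dd y\wedge\dd\bar y}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We describe the collapsing Calabi-Yau metrics on a compact manifold of dimension at least three fibred over a curve, when the fibres have conical singularities. This covers polarised Lefschetz fibrations, as predicted by Y.~Li, and all K3 fibred 3-folds with ADE fibres. For Lefschetz K3 fibrations we improve the exponent of convergence to the $\C^3$ bubble from below $1/20$ to $1/3$, which is optimal.
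\end{abstract}

\section{Introduction and background}

Let $\pi:X\to Y$ be a holomorphic fibration of a compact Calabi-Yau (CY) manifold of dimension $n=m+1\geq3$ over a Riemann surface. We assume that $\pi$ has finitely many critical points, and that the fibres $X_y$ are connected with canonical singularities. Fix K\"ahler forms $\omega_X,\omega_Y$ and the CY volume form $\dd V$, with $\int_{X_y}\omega_X^m=\int_Y\omega_Y=\int_X\dd V=1$. We study the CY metrics $\tilde\omega_t\in[\omega_X+t^{-1}\pi^*\omega_Y]$ as $t\to0$.

In a local coordinate $y$ on $Y$, write $\dd V=\dy\wedge\mu_y$ and $A(y)=\int_{X_y}\mu_y$. The base carries the metric $\tilde\omega_Y=A\,\dy$. Each fibre carries a CY metric $\omega_y\in[\omega_X|_{X_y}]$ with $\omega_y^m=\mu_y/A(y)$; see \cite{EGZ} for singular fibres. Together they form the semi-Ricci-flat metric
\[
\omega_{SRF}=\omega_y^\sharp+t^{-1}\tilde\omega_Y ,
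\]
where $\sharp$ extends a fibrewise form by zero on a fixed horizontal distribution.

Away from the singular fibres $\tilde\omega_t$ is asymptotic to $\omega_{SRF}$, and is understood to all orders \cite{To,HT}. Around a singular fibre $X_0$, Li \cite{Li3} identified the pointed Gromov-Hausdorff limit as $X_0\times\C$. Neither result sees the scale at which curvature concentrates. For Lefschetz K3 fibrations this scale was reached by Li's gluing construction \cite{Li2}: the bubble is the exotic CY metric on $\C^3$, and the error is $O(t^\gamma)$ for each $\gamma<1/20$. In \cite[\S4.2]{Li2} he predicted the same picture in higher dimensions and for other isolated critical points, with the metrics of \cite{CR,Sz1} as bubbles. Noncompact gluing theorems have since been proved by Yan \cite{Yan} for certain affine hypersurfaces, and by Liang \cite{Liang} for Lefschetz K3 fibrations over $\C$. We know of no compact case beyond \cite{Li2}. This paper proves the prediction.

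For weights $w_i>0$ write $a\cdot z=(a^{w_1}z_1,\dots,a^{w_n}z_n)$. Let $f$ be a polynomial on $\C^n$ with an isolated critical point at $0$ and $f(a\cdot z)=a^df(z)$, and put $V_y=f^{-1}(y)$. Suppose that $V_0$ has a Ricci-flat K\"ahler cone metric $\ddb r^2$ with $r(a\cdot z)=ar(z)$, and extend $r$ homogeneously to $\C^n$. By \cite{Li1,CR,Sz1} there is a complete CY metric $\omega_f$ on $\C^n$ with tangent cone $\C\times V_0$ at infinity; we recall it in section \ref{models}.

\begin{defn}
A critical point $p\in X_0$ is \emph{conical of degree $d$ and rate $\lambda>0$} if there are holomorphic coordinates $z$ centred at $p$ in which $y=f(z)$ for such an $f$, and
\[
\omega_0=\ddb(r^2+D),\qquad |\nabla^kD|=O(r^{2+\lambda-k})\text{ on }V_0\text{ for all }k.
\]
\end{defn}

This is a condition on the singular fibre alone (Lemma \ref{adapted}). It always holds if $n=3$. If $[\omega_X]$ is rational, it holds whenever the germ $(X_0,p)$ is biholomorphic to the vertex of a CY cone, by \cite{HS,CS}. The rate may always be decreased. We scale $y$ so that $A(0)=1$, and put
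\[
\epsilon=t^{1/(2d-2)},\qquad F_t(z)=\epsilon\cdot z,\qquad \omega_{f,t}=\epsilon^2(F_t)_*\omega_f .
\]
Our main result is a global gluing theorem (Theorem \ref{gluing}). Near a critical point it gives the following.

\begin{thm}\label{main}
Suppose that all critical points are conical. Choose $0<\sigma<1$ with $\sigma d'<2m$ for the degree $d'$ of each critical point on $X_0$. Let $p\in X_0$ have degree $d$ and rate $\lambda<\nu:=\sigma(d-1)$. Then, on a neighbourhood of $p$ independent of $t$ and with norms taken in $\omega_{f,t}$,
\begin{align*}
|\nabla^k(\tilde\omega_t-\omega_{f,t})|&\leq C_k(r+\epsilon)^{\lambda-k}&&\text{for all }k\geq 0,\\
|\tilde\omega_t-\omega_{SRF}|&\leq C(\epsilon/r)^{\nu}&&\text{where }r\geq\epsilon .
\end{align*}
In particular $\epsilon^{-2}F_t^*\tilde\omega_t=\omega_f+O(\epsilon^\lambda)$ in $C^\infty_{loc}(\C^n)$.
\end{thm}

In the two basic cases the exponents are explicit.

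\begin{thm}\label{lefschetz}
Let $\pi$ be a Lefschetz fibration, with any number of nodes per fibre. If $n\geq4$, assume that $[\omega_X]$ is rational. Then at each node $\epsilon=t^{(n-2)/2n}$, and in $C^\infty_{loc}(\C^n)$
\[
\epsilon^{-2}F_t^*\tilde\omega_t=\omega_f+O(\epsilon^{\lambda_n}),\qquad
\lambda_n=\sqrt{n^2+\tfrac{8(n-1)}{n-2}}-n .
\]
For $n=3$ the error is $O(t^{1/3})$. On some Lefschetz K3 fibred 3-folds it cannot be made $o(t^{1/3})$ by any other choice of embeddings centred at the node.
\end{thm}

\begin{thm}\label{ade}
Let $n=3$, so that the fibres have ADE singularities, and let $[\omega_X]$ be any K\"ahler class. Let $p$ be a critical point with Coxeter number $h$, and let $h'$ be the largest Coxeter number on its fibre. Then $\epsilon^{-2}F_t^*\tilde\omega_t=\omega_f+O(t^\gamma)$ in $C^\infty_{loc}(\C^3)$, where $f$ is the ADE polynomial. Here $\gamma=1/(2h-1)$ if $h'<2h-1$, for instance if $p$ is alone on its fibre. Otherwise $\gamma$ is any number below $1/h'$.
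\end{thm}

The plan of the proof is that of \cite{Li2}, with two changes. First, we superpose the bubble and the fibre metrics instead of interpolating between them. The volume error is then the product of two small quantities rather than their sum. Secondly, we invert the Laplacian with a single weight, which may be arbitrarily close to the scale invariant one. This is possible because we estimate only $\ddb u$, and the harmonic functions which would obstruct an estimate on $u$ are pluriharmonic.

Li already treats functions on the base in this way. The pluriharmonicity of subquadratic harmonic functions goes back to Cheeger-Tian and Conlon-Hein; see \cite{CH,HS,Chiu}. Iterating over scales modulo such functions is an idea we take from \cite{Sz2,CS} and from Schauder theory on cones \cite{dBE}.

\begin{rmk}
Throughout, $t$ is small, the positive constants $c,C$ do not depend on $t$ or $y$, and $\Delta_\omega=\mathrm{Tr}_\omega\ddb$.
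\end{rmk}

\section{Construction of the metric ansatz}

\subsection{Charts and weighted norms}\label{charts}

We recall from \cite[\S2]{Sz1} that $w_i>1$, $d>2$ and $\sum w_i=d+m$. There is a constant multiple $\dd V^\circ=\dy\wedge\mu^\circ_y$ of Lebesgue measure, where $y=f$, such that $\mu_0^\circ=(\ddb r^2)^m$. The link of $V_0$ has finite fundamental group and $V_0$ is normal. Hence a pluriharmonic function on a punctured neighbourhood of the vertex is the real part of a function holomorphic at the vertex.

We take $r$ smooth and positive on $\C^n\setminus0$, with $r(e^a\cdot z)=|e^a|r(z)$ for $a\in\C$. On $X$, let $r$ agree with this function on a coordinate neighbourhood $U_p$ of each critical point, and be smooth and positive elsewhere. Let $\chi_p$ be a cutoff function supported in $U_p$ and equal to $1$ where $r\leq r_0$. The horizontal distribution defining $\sharp$ is complex, and dilation invariant on $U_p$. Fix a smooth function $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$.

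Choose $\sigma$ for each singular fibre and $\lambda<\nu$ for each critical point as in Theorem \ref{main}. Increasing $\sigma$ only strengthens that theorem, so we may assume that $2+\lambda-\sigma d$ is not the degree of a homogeneous harmonic function on $V_0$. Extend $\sigma$ to a smooth function $Y\to(0,1)$, constant near each critical value. Exponents of $r$ may vary with the critical point; where $r\sim1$ their values are immaterial. Put
\[
\ell=\max(r,\epsilon),\qquad q=t^{1/2}\ell^{1-d},\qquad s=|y|/r^d .
\]
Both $q$ and $s$ are bounded. Away from the singular fibres we set $s=1$.

Cover $\{r=1\}\subset\C^n$ by finitely many holomorphic charts $(\xi_1,\dots,\xi_m,y)$, transport them by dilations, and add finitely many such charts on the rest of $X$. Each noncritical point $x$ then has a chart $\{|\xi|<c,\ |y-y(x)|<cr(x)^d\}$ on which $r\sim r(x)$. We write
\[
T=O_r(W),\qquad T=O_y(W),\qquad T=O_t(W)
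\]
if all real derivatives $\partial_\xi^j(\varrho\,\partial_y)^k$ of the coefficients of $T$ are bounded at $x$ by $C_{jk}W(x)$, where $\varrho$ is the value at $x$ of $r^d$, $|y|$, $t^{1/2}r$ respectively. Coefficients of fibrewise forms refer to the coframe $r(x)\dd\xi_j$. For forms on the total space we add $t^{-1/2}\dd y$ to the coframe. On $\{r\leq\epsilon\}$, the symbol $O_t$ refers instead to the coordinates $z'=\epsilon^{-1}\cdot z$ and the coframe $\epsilon\,\dd z'_j$. Two rules follow directly, for $W$ a product of powers of $r$, $|y|$ and $t$.
\begin{itemize}
\item[(R1)] On $\{r\geq\epsilon\}$, if $u=O_r(r^2W)$ then $\ddb u=(\ddb u)^\sharp+O_t(qW)$. If $u=O_y(r^2W)$, the same holds on $\{s\geq q\}$ with error $O_t(qW/s)$.
\item[(R2)] If $u=O_r(r^a)$ vanishes for $y=0$, then $u=O_y(sr^a)$, and $u=O_t(qr^a)$ on $\{r\geq\epsilon,\ s\leq3q\}$.
\end{itemize}

Let $\norm T_x$ be the $C^{0,1/2}$ norm of the coefficients of $T$ on a small ball of fixed radius about $x$. We use the coordinates $\xi$ on a fibre, and $(\xi,y/(t^{1/2}r(x)))$ or $z'$ on the total space. The weighted H\"older norm is $\norm T_W=\sup_x\norm T_x/W(x)$.

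Write $\omega_0=\omega_X+\ddb\psi_0$ on $X_0$. Extend $D$ to $U_p$ by a dilation equivariant retraction and a dilation invariant cutoff. By the remark on pluriharmonic functions, $r^2+D-\psi_0$ is the restriction of a local potential for $\omega_X$. So $\psi_0$ extends to a neighbourhood of $X_0$, smoothly off the critical points, in such a way that
\[
\hat\omega:=\omega_X+\ddb\psi_0=\ddb(r^2+D)\text{ on }U_p,\qquad D=O_r(r^{2+\lambda}).
\]

On $U_p$ we have $\mu_y=e^{\re H}\mu_y^\circ$ with $H$ holomorphic, and $\re H=O(r^\lambda)$ on $V_0$. The homogeneous parts of $H$ with degree in $(0,\lambda)$ therefore vanish on $V_0$. They are divisible by $f$, hence zero since $\lambda<d$. Thus $\re H=O_r(r^\lambda)$. Computing fibrewise, we obtain
\begin{equation}\label{e0}
e_0:=\frac{\hat\omega^m-(\ddb r^2)^m-\mu_y+\mu_y^\circ}{\mu_y^\circ}=O_r(r^\lambda),\qquad e_0|_{X_0}=0 .
\end{equation}

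\subsection{Geometry of the model metrics}\label{models}

In this section and the next we work on $\C^n$ with $t=\epsilon=1$. By \cite[Theorem 2.1]{CH} (see \cite[\S2]{Sz1}), there is a unique K\"ahler potential $\Psi$ on $V_1$ with $(\ddb\Psi)^m=\mu_1^\circ$ and $\Psi-r^2=O(r^{2-\beta})$, with derivatives, for all $2<\beta<\min(d,2m)$. By uniqueness it extends to $\C^n\setminus V_0$ with $\Psi(e^a\cdot z)=|e^a|^2\Psi(z)$. We put $\Psi=r^2$ on $V_0$.

In our charts the Euler field $E=d^{-1}\sum w_iz_i\partial_{z_i}$ has the form $y\partial_y+O_r(1)\partial_\xi$. An $O_y$ bound is therefore equivalent to bounds on the fibre derivatives after repeated application of $E$ and $\bar E$. By homogeneity,
\begin{equation}\label{Psi}
\Psi-r^2=O_y(s^\sigma r^2),\qquad (\ddb\Psi)^m=\mu_y^\circ\text{ on }V_y .
\end{equation}

\begin{thm}[\cite{Sz1}; see also \cite{Li1,CR}]\label{cited}
There is a complete K\"ahler metric $\omega_f=\ddb\Phi$ on $\C^n$ with Euclidean volume growth and $\omega_f^n=n\,\dd V^\circ$. On $\{r\geq1\}$ it is uniformly equivalent to $\dy+(\ddb\Psi)^\sharp$, and $|\Phi-|y|^2-\Psi|\leq Cr^{2-c}$.
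\end{thm}

This is what the proof of \cite[Theorem 1]{Sz1} produces; compare \cite[\S2]{Sz2}. To read off the last bound, put $\rho=|y|+r\leq Cr^d$. The potential constructed there is a sum of three terms. The first is $|y|^2+\Psi$, with $\Psi$ cut off to $r^2$ where $r\gtrsim\rho^\alpha$, for some $\alpha>1/d$. The second is $O(\rho^\delta(r/\rho)^\tau)$, with $\delta<2/d$ and $\tau<0$ as close to zero as we wish. The third is bounded.

We need better decay. Set
\[
\Phi_\infty=|y|^2+r^2+\theta(|y|/r)(\Psi-r^2),\qquad\Phi'=\Phi-\Phi_\infty .
\]
Note that $|y|/r=s/q$, and that $s^\sigma q/s\leq q^\sigma$ for $s\geq q$. So (R1) and \eqref{Psi} give, on $\{r\geq1\}$,
\begin{equation}\label{Phiinfty}
\ddb\Phi_\infty=\omega^\circ+O_t(q^\sigma),\qquad
\omega^\circ:=t^{-1}\dy+
\begin{cases}(\ddb r^2)^\sharp,& s\leq3q,\\ (\ddb\Psi)^\sharp,& s\geq2q.\end{cases}
\end{equation}
Either formula may be used on the overlap. With (R2) this yields $(\ddb\Phi_\infty)^n=(1+O_t(r^{-\nu}))\,\omega_f^n$.

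By Calabi's interior estimates, the Ricci-flat metric $\omega_f$ is $O_t(1)$. Subtracting the two volume forms gives, for large $r$, a uniformly elliptic linear equation for $\Phi'$ with $O_t(1)$ coefficients. After decreasing $c$, Schauder estimates give
\begin{equation}\label{crude}
\Phi'=O_t(r^{2-c})\quad\text{on }\{r\geq1\},\qquad 0<c<1 .
\end{equation}

\subsection{Harmonic analysis for the model metrics}

Let $M$ be $(V_1,\ddb\Psi)$ or $(\C^n,\omega_f)$, of complex dimension $N$. It is Ricci-flat with Euclidean volume growth. So the mean value inequality holds, and the Green function satisfies $G\leq C\dist^{2-2N}$ and $|\nabla G|\leq C\dist^{1-2N}$, by the Li-Yau and Cheng-Yau estimates.

The functions $\ell$ and $y$ are Lipschitz, and $V_y\cap\{r\leq\tau\}$ has volume at most $C\tau^{2m}$. Integrating along the fibres first, we find
\begin{equation}\label{average}
\fint_{B(x,R)}\ell^{-b}\leq C\max(R,\ell(x))^{-b},\qquad0\leq b<2m .
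\end{equation}

Given $x\in M$, put $\QQ_R=\{r\leq R,\ |y-y(x)|\leq R\}$. If $R\geq K\ell(x)$ with $K$ large, then $B(x,cR)\subset\QQ_R\subset B(x,CR)$. For the second inclusion, move along a fibre to $r\sim R$ and then horizontally.

Now let $R/\ell(x)\to\infty$, and use the functions $R^{-1}(y-y(x))$ and $R^{-1}\cdot z$ to embed $M$. By \eqref{Psi}--\eqref{crude}, the metric scaled by $R^{-2}$ converges smoothly, away from $r=0$, to the cone $V_0$ or $\C\times V_0$.

\begin{lem}\label{harmonic}
For small $\delta>0$ there are $K,C$ with the following property. If $R\geq K\ell(x)$ and $u$ is harmonic on $\QQ_R$ with $|u|\leq1$, then there is a function
\[
P=\re\Big(c_0+c'R^{-1}(y-y(x))+\sum_{w_i<2}c_iR^{-w_i}z_i\Big),\qquad|c_0|,|c'|,|c_i|\leq C,
\]
such that $|u-P|\leq C(\tau/R)^{2-\delta}$ on $\QQ_\tau$ whenever $K\ell(x)\leq\tau\leq R$.
\end{lem}

\begin{proof}
We treat $M=\C^n$; for $V_1$ omit the variable $y$.

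First let $u$ be harmonic on $\{|y|<1,\ 0<r<1\}\subset\C\times V_0$, with $|u|\leq1$. The maximum principle holds for bounded functions, since $r^{2-2m}$ is a barrier along $r=0$. Let $\tau$ be a real Euclidean coordinate on $\C$ vanishing at a given interior point. On $\{0\leq\tau\leq c\}$, the odd part of $u$ under $\tau\mapsto-\tau$ is bounded by the supersolution $\chi+C\tau(2c-\tau)$. Here $\chi\geq0$ is a function of the other variables with bounded Laplacian, equal to $0$ near the point and to $1$ near the boundary. This bounds $\partial_\tau u$ uniformly up to $r=0$. By repetition, all $y$-derivatives of $u$ are bounded on $\{|y|,r\leq1/2\}$.

Thus $u(0,\cdot)$ and $\partial_yu(0,\cdot)$ are bounded functions on $V_0$ with bounded Laplacian. By separation of variables \cite[\S2.1]{HS}, each is a sum of homogeneous harmonic functions of degree in $[0,2)$ and a remainder $O(r^{2-\delta/2})$, with uniform bounds. The nonconstant summands have degree greater than $1$ and are pluriharmonic \cite[Theorem 2.14]{HS}. As all $w_i>1$, they are linear in $z,\bar z$. Taylor expansion in $y$ gives $|u-P|\leq C(|y|+r)^{2-\delta/2}$ for a $P$ of the stated form.

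Next we claim that for some $\vartheta<1/4$ and $K$, any $u$ as in the lemma admits such a $P$ with $|u-P|\leq\vartheta^{2-\delta}$ on $\QQ_{\vartheta R}$. Consider a sequence $u_j$ with $R_j/\ell(x_j)\to\infty$. A subsequence converges away from $r=0$ to a harmonic function on the cone, and we take its $P$. The functions $u_j-P$ are harmonic and bounded, and a thin neighbourhood of $r=0$ has uniformly small rescaled volume. So for large $j$ the average of $|u_j-P|$ on $\QQ_{2\vartheta R_j}$ is at most $C\vartheta^{2-\delta/2}$. The mean value inequality gives the same bound pointwise on $\QQ_{\vartheta R_j}$, with $C$ independent of $\vartheta$. The claim follows for small $\vartheta$.

Finally iterate the claim at the radii $\vartheta^jR\geq K\ell(x)$, and let $P$ be the sum of the resulting functions $P_j$. Let $w^*<2$ be the largest of $1$ and the weights $w_i<2$. For $j\geq k$ we have $|P_j|\leq C\vartheta^{j(2-\delta)+(k-j)w^*}$ on $\QQ_{\vartheta^kR}$, term by term. If $\delta<2-w^*$, these bounds sum to $C\vartheta^{k(2-\delta)}$.
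\end{proof}

\begin{lem}\label{local}
Let $0<\delta<b<2m$ and $R\geq\ell(x)$. For any function $u$,
\[
\ell(x)^b\norm{\ddb u}_x\leq C\sup_{x'\in B(x,R)}\ell(x')^b\norm{\Delta u}_{x'}
+C\ell(x)^{b-\delta}R^{\delta-2}\fint_{B(x,R)}|u| .
\]
\end{lem}

\begin{proof}
Write $\ell=\ell(x)$. If $u$ is harmonic on $B(x,\tau)$ with $\tau\geq\ell$, then
\begin{equation}\label{hess}
\norm{\ddb u}_x\leq C(\tau/\ell)^\delta\tau^{-2}\fint_{B(x,\tau)}|u| .
\end{equation}
For bounded $\tau/\ell$ this is an interior estimate. Otherwise use the mean value inequality and Lemma \ref{harmonic}, and apply the interior estimate to $u-P$.

In general we may assume that the supremum in the statement is at most $1$. Let $B_j=B(x,\min(2^j\ell,R))$ and $B_{-1}=\emptyset$. Let $u_j$ be the Green potential whose Laplacian is $\Delta u$ on $B_j\setminus B_{j-1}$ and zero elsewhere. By \eqref{average}, $\fint_{B_j}|u_j|\leq C(2^j\ell)^{2-b}$. The Schauder estimate for $j=0$, and \eqref{hess} on $B_{j-1}$ for $j\geq1$, give
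\[
\norm{\ddb u_j}_x\leq C\,2^{j(\delta-b)}\ell^{-b},
\]
which is summable. The function $u-\sum u_j$ is harmonic on $B(x,R)$, and the average of its absolute value is at most $\fint|u|+CR^{2-b}$. Apply \eqref{hess} to it.
\end{proof}

\begin{prop}\label{decay}
After subtracting a pluriharmonic function from $\Phi$, we have $\dd\Phi'=O_t(r^{1-\nu})$ on $\{r\geq1\}$.
\end{prop}

\begin{proof}
Since $\min(d,2m)(1-1/d)>1$, we may increase $\sigma$ in this proof so that $\nu>1$. Let $u$ be $\Phi'$ cut off near the origin. The Monge-Amp\`ere equation expresses $\Delta u$ as $O_t(\ell^{-\nu})$ plus terms at least quadratic in $\ddb u$. So if $\norm{\ddb u}_{\ell^{-b}}$ is finite, then $\norm{\Delta u}_{\ell^{-b'}}$ is finite for $b'=\min(2b,\nu)$. Apply Lemma \ref{local} with $\delta<\min(c,b')$ and let $R\to\infty$. By \eqref{crude} the last term disappears, so $\norm{\ddb u}_{\ell^{-b'}}$ is finite. Starting from $b=c$, we reach $b=\nu$ in finitely many steps.

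Put $u'(x)=-\int(G(x,\cdot)-G(0,\cdot))\Delta u$. By \eqref{average} and $\nu>1$ we have $|\dd u'|\leq C\ell^{1-\nu}$. The function $u-u'$ is harmonic with growth of order at most $2-c$, so it is pluriharmonic by \eqref{hess}. Subtract it from $\Phi$. Higher derivatives follow from Schauder estimates for $\Phi'-\Phi'(x)$ in the chart at $x$.
\end{proof}

\subsection{CY metrics on the fibres near a singular fibre}\label{fibres}

For small $y\neq0$ we obtain $\omega_y$ by perturbing
\[
\omega_y'=\Big(\hat\omega+\ddb\sum_{p\in X_0}\chi_p(\Psi-r^2)\Big)\Big|_{X_y}.
\]
This is a K\"ahler metric: near $p$ it is $\ddb\Psi+O_y(r^\lambda)$, and elsewhere it tends to $\omega_0$. Such gluings are well known \cite{Sp,Li2,Be}, but we need precise control of the dependence on $y$.

Given $b>0$, let $\mathcal P$ be the real span of those functions among $1,\re z_i,\im z_i$ whose degree is less than $2-b$. Let $\Pi_p$ be the orthogonal projection onto $\mathcal P$ in $L^2(V_y\cap\{r\leq K|y|^{1/d}\},\mu_y^\circ)$, for a fixed large $K$. It commutes with the maps $z\mapsto e^a\cdot z$.

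\begin{lem}\label{potential}
Let $u$ be a function on a smooth fibre, vanishing at a point where $r\geq r_0$.
\begin{itemize}
\item[(a)] If $2<b<2m$ and $|\ddb u|\leq r^{-b}$, then $|u|\leq Cr^{2-b}$.
\item[(b)] Let $0<b<2m$, where $2-b$ is not the degree of a homogeneous harmonic function on $V_0$. If $y$ is small and $\norm{\ddb u}_{r^{-b}}\leq1$, then $\Pi_pu$ has bounded coefficients and $|u-\Pi_pu|\leq Cr^{2-b}$ on $U_p$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{average}, the Green potential of $r^{-b}$ on $V_1$ is $O(r^{2-b})$. Rescaled to $V_y$, it is a barrier on $\{r\leq r_0\}$, so
\[
|u|\leq Cr^{2-b}\sup r^b|\ddb u|+\sup_{r\geq r_0}|u| .
\]
If the last term were unbounded along a sequence, we could divide by it and pass to a limit. The limit is a nonzero pluriharmonic function on the regular part of a fibre, vanishing at a point. It extends over the singular points and so is constant, a contradiction.

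(b) By (a) with a larger exponent, $u$ is bounded on $\{r\geq r_0\}$. On $V_1$, the map $\Delta:C^{2,1/2}_{2-b}\to C^{0,1/2}_{-b}$ has a bounded right inverse, because $2-b>2-2m$ is not an exceptional weight \cite[\S2]{CH}. After rescaling, we can write $u$ on $V_y\cap\{r\leq r_0\}$ as $O(r^{2-b})$ plus a function harmonic for $\ddb\Psi$. The latter is bounded by the maximum principle. Lemma \ref{harmonic} with $\delta<b$ then gives $u=P+O(r^{2-b})$, where $P\in\mathcal P$ has bounded coefficients.

By scaling, a basis function of degree $k$ has coefficient $O(|y|^{(2-b-k)/d})$ in $\Pi_pu-P=\Pi_p(u-P)$. Since $r\geq c|y|^{1/d}$, both assertions follow.
\end{proof}

\begin{lem}\label{fibrelinear}
For $0<b<2m$ and small $y\neq0$, we have $\norm{\ddb u}_{r^{-b}}\leq C\norm{\Delta_{\omega_y'}u}_{r^{-b}}$ on $X_y$.
\end{lem}

\begin{proof}
We first show that, for every $x$,
\begin{equation}\label{absorb}
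r(x)^b\norm{\ddb u}_x\leq\tfrac14\norm{\ddb u}_{r^{-b}}+C\norm{\Delta_{\omega_y'}u}_{r^{-b}}+C\norm u_{L^1}.
\end{equation}
If $r(x)\leq r_1$, apply the scale invariant Lemma \ref{local} on $V_y$ with $R\sim r_1$. Replacing the Laplacian of $\ddb\Psi$ by that of $\omega_y'$ costs $Cr_1^\lambda\norm{\ddb u}_{r^{-b}}$, with $C$ independent of $r_1$. Fix $r_1$ with $Cr_1^\lambda\leq1/4$. If $r(x)\geq r_1$, use the Schauder estimate.

If the lemma fails, there are $y_j\to0$ and $u_j$ with $\norm{\ddb u_j}_{r^{-b}}=1$ and $\norm{\Delta u_j}_{r^{-b}}\to0$. Normalise $u_j$ as in Lemma \ref{potential}, so that $|u_j|\leq Cr^{2-\beta}$ for some $\beta<2m$. A subsequence converges to a harmonic function on the regular part of $X_0$, with the same bound, which vanishes at a point. It is zero by Lemma \ref{liouville} below, whose proof is independent of this section. Hence $\norm{u_j}_{L^1}\to0$, contradicting \eqref{absorb}.
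\end{proof}

The nonlinear step will be used twice.

\begin{lem}\label{perturb}
Let $\omega$ be a K\"ahler metric on $X$ or on a smooth fibre, of dimension $N$. Assume that in the charts defining $\norm\cdot_x$ its coefficients are uniformly positive and bounded with all derivatives, and $W\sim W(x)$. Assume also that $\norm{\ddb u}_W\leq C\norm{\Delta_\omega u}_W$ for all $u$. Let $F=O(W)$ with all derivatives, and $\int F\omega^N=0$. If $\sup W$ is small enough, then the solution of $(\omega+\ddb u)^N=(1+F)\omega^N$ satisfies $\ddb u=O(W)$ with all derivatives.
\end{lem}

\begin{proof}
For $g=\Delta_\omega u$, the equation reads $g=F-\mathcal N(\ddb\Delta_\omega^{-1}g)$. Here $\mathcal N$ collects the terms of order at least two, and its integral vanishes. Since $\norm{TT'}_W\leq C\sup W\norm T_W\norm{T'}_W$, the right side is a contraction on the ball $\norm g_W\leq2\norm F_W$ of functions with zero integral. In each chart, $\ddb u$ has a local potential of relative size $O(W)$ in $C^{2,1/2}$. Schauder estimates for this potential give the higher derivatives.
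\end{proof}

\begin{prop}\label{smoothing}
For small $y\neq0$ we have $A-1=O_y(|y|^\sigma)$ and $\omega_y=(\omega_X+\ddb\psi)|_{X_y}$, where
\[
\psi=\psi_0+v+\sum_{p\in X_0}\chi_p(\Psi-r^2+P_p),\qquad v=O_y(s^\sigma r^{2+\lambda}).
\]
Each $P_p$ is a combination of $1,\re z_i,\im z_i$ whose coefficients are functions of $y$ and are $O_y(|y|^\sigma)$.
\end{prop}

\begin{proof}
Put $b=\sigma d-\lambda\in(0,2m)$ and $W=s^\sigma r^\lambda=|y|^\sigma r^{-b}$. Then $W\leq C|y|^{\lambda/d}$ near $p$, so $\sup_{X_y}W\to0$.

We claim that $\omega_y'^m=(1+O_y(W))\mu_y$. Where $r\sim1$ this follows from \eqref{Psi} and (R2). Near $p$,
\[
\omega_y'^m-\mu_y=\big[(\ddb(\Psi+D))^m-(\ddb\Psi)^m\big]-\mu_y+\mu_y^\circ .
\]
Every term in the bracket has a factor $\ddb D$. So replacing $\Psi$ by $r^2$ changes it by $O_y(W)$, and what remains is $e_0\mu_y^\circ$. This is $O_y(W)$ by \eqref{e0} and (R2), proving the claim.

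Choose a holomorphic section of $\pi$ near $y=0$ avoiding the sets $U_p$. Extend $E$ from the $U_p$ to a smooth lift of $y\partial_y$ tangent to this section. Let $Z^k$ denote any $k$-fold composition of Lie derivatives along $\re E$ and $\im E$. These act on fibrewise forms and commute with integration over fibres. Since $r^{-b}$ has bounded integral on the fibres,
\[
A-1=\int_{X_y}(\mu_y-\omega_y'^m)=O_y(|y|^\sigma).
\]

Write $\omega_y=\omega_y'+\ddb\phi$ with $\phi=0$ on the section; $\phi$ is smooth for $y\neq0$. Then
\begin{equation}\label{fibreMA}
(\omega_y'+\ddb\phi)^m-\omega_y'^m=F\omega_y'^m,\qquad F=O_y(W).
\end{equation}
We show by induction on $k$ that, on each fibre, $\ddb Z^k\phi=O(W)$ with all fibre derivatives. As $Z^k\phi$ vanishes on the section, Lemma \ref{potential}(a) and Schauder estimates then give $Z^k\phi=O(W)$ with all fibre derivatives where $r\sim1$.

The case $k=0$ follows from Lemmas \ref{fibrelinear} and \ref{perturb}. It implies that Lemma \ref{fibrelinear} holds for $\omega_y$ as well. For $k\geq1$ apply $Z^k$ to \eqref{fibreMA}. Near $p$ the field $E$ is holomorphic, so $Z^k$ commutes with the fibrewise $\ddb$. Elsewhere the commutator involves only fibre derivatives of $Z^j\phi$ with $j<k$. Apart from $m\,\omega_y^{m-1}\wedge\ddb Z^k\phi$, every term therefore has a factor already known to be $O(W)$, and its other factors are bounded. Thus $\Delta_{\omega_y}Z^k\phi=O(W)$ with all fibre derivatives. Lemma \ref{fibrelinear} and Schauder estimates complete the induction.

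Put $P_p=\Pi_p\phi$ and $v=\phi-\sum\chi_pP_p$. Now $Z^k$ commutes with $\Pi_p$ and acts on $\mathcal P$ by a constant matrix. So Lemma \ref{potential}(b) for $|y|^{-\sigma}Z^k\phi$, followed by Schauder estimates, gives the bounds on $P_p$ and $v$.
\end{proof}

\subsection{Superposing the bubble and the fibre metrics}

Extend $\psi$ smoothly over all regular values, keeping $\omega_y=(\omega_X+\ddb\psi)|_{X_y}$. Near a singular fibre put
\[
\theta_t=\theta\big(|y|/(t^{1/2}r)\big),\qquad\theta_t'=\theta(|y|/t^{1/2}),\qquad\Phi_t'(z)=\epsilon^2\Phi'(\epsilon^{-1}\cdot z).
\]
Rescaling \eqref{Phiinfty} and Proposition \ref{decay} gives
\begin{gather}
\omega_{f,t}=\ddb\big(t^{-1}|y|^2+r^2+\theta_t(\Psi-r^2)+\Phi_t'\big),\qquad\omega_{f,t}^n=\tfrac nt\dd V^\circ,\notag\\
\dd\Phi_t'=O_t(rq^\sigma),\qquad\omega_{f,t}=\omega^\circ+O_t(q^\sigma)\qquad\text{on }\{r\geq\epsilon\}.\label{scaled}
\end{gather}

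Let $c_t(y)$ be the restriction of $\Phi_t'$ to a fixed holomorphic section of $f$ over a small disc, lying in $\{r\sim r_0\}$. Let $\chi_p'$ be a fixed cutoff function equal to $1$ near $p$, supported in $U_p$ and over this disc. By \eqref{scaled}, $\Phi_t'-c_t=O_t(t^{\sigma/2})$ where $r\sim1$. Moreover
\begin{equation}\label{harmless}
\ddb c_t=O_t(t^{\sigma/2}),\qquad\ddb(\theta_t'P_p)=O_t(t^{\sigma/2}).
\end{equation}
In the second estimate, each term contains a $y$-derivative of a coefficient of $\theta_t'P_p$, and $z_i$ and $\dd z_i$ are $O_t(1)$.

Near each singular fibre define
\[
\psi_t=\psi_0+\theta_tv+\sum_p\Big\{\chi_p\big(\theta_t(\Psi-r^2)+\theta_t'P_p-(1-\theta(r/\epsilon))D\big)+\chi_p'(\Phi_t'-c_t)\Big\}.
\]
Outside the disc this equals $\psi$, and we set $\psi_t=\psi$ on the rest of $X$. On the base, replace $A$ by $1+\theta_t'(A-1)$ near each critical value. Restore the total mass $1$ by adding an $O(t)$ multiple of a fixed form supported away from the discs. This turns $\tilde\omega_Y$ into a smooth form $\omega_{Y,t}$. Our ansatz and weight are
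\[
\omega_t=\omega_X+t^{-1}\omega_{Y,t}+\ddb\psi_t,\qquad W_t=t^{\sigma/2}\ell^{\lambda-\nu}=q^\sigma\ell^\lambda .
\]
Note that $W_t\geq ct^{\sigma/2}$, and that $W_t\leq\epsilon^\lambda$ near $p$. In particular $\sup W_t\to0$.

\begin{prop}\label{ansatz}
The form $\omega_t$ is a smooth K\"ahler metric in $[\tilde\omega_t]$, and:
\begin{itemize}
\item[(i)] $\omega_t=\omega_{f,t}+O_t(\ell^\lambda)$ on a fixed neighbourhood of each critical point;
\item[(ii)] on $\{r\geq2\epsilon\}$, up to an error $O_t(q^\sigma)$, it equals $\omega_{SRF}$ where $s\geq2q$, and $t^{-1}\dy+\hat\omega^\sharp$ where $s\leq3q$;
\item[(iii)] $\omega_t^n=(1+O_t(W_t))\frac nt\dd V$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $r\sim1$. Where $s\leq3q$ we have $\psi_t-\psi_0=O_t(t^{\sigma/2})$. Where $s\geq2q$ we have $\psi_t-\psi=O_t(t^{\sigma/2})$, and (R1) applies to $\psi-\psi_0=O_y(|y|^\sigma)$. Away from the singular fibres, $\psi$ is a fixed smooth function. In each case the base form contributes $O_t(t^{\sigma/2})$. This proves (ii) here. Then (iii) follows from $\omega_{SRF}^n=\frac nt\dd V$ and (R2).

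Where $\chi_p=\chi_p'=1$, the definition and \eqref{harmless} give
\[
\omega_t=\omega_{f,t}+t^{-1}\theta_t'(A-1)\dy+\ddb\big(\theta(r/\epsilon)D+\theta_tv\big)+O_t(t^{\sigma/2}).
\]
All terms are smooth, as $\theta_t$ vanishes for $r\leq c\epsilon$. For $r\leq2\epsilon$ we get $\omega_t=\omega_{f,t}+O_t(\epsilon^\lambda)$. Since $\re H=O_t(\epsilon^\lambda)$ there, (i) and (iii) hold.

For $r\geq2\epsilon$, (R1) and Proposition \ref{smoothing} give
\begin{equation}\label{beta}
\omega_t=\omega_{f,t}+\beta+O_t(W_t),\qquad
\beta=\begin{cases}(\ddb D)^\sharp,&s\leq3q,\\ \omega_{SRF}-\omega^\circ,&s\geq2q.\end{cases}
\end{equation}
Indeed, in the first case $\theta_tv=O_t(r^2W_t)$. In the second case
\[
\beta=t^{-1}(A-1)\dy+(\ddb(D+v))^\sharp,
\]
and the errors in (R1) are $qr^\lambda$ and $qs^{\sigma-1}r^\lambda$, both at most $W_t$. In both cases $\beta=O_t(r^\lambda)$. Together with \eqref{scaled}, this proves (i) and (ii), which imply positivity.

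The product of $\beta$ and $\omega_{f,t}-\omega^\circ$ is $O_t(W_t)$. Hence
\[
\omega_t^n=\omega_{f,t}^n+\big[(\omega^\circ+\beta)^n-(\omega^\circ)^n\big]+O_t(W_t).
\]
In the second case the bracket is exactly $\frac nt(\dd V-\dd V^\circ)$. In the first case it has the extra term $\frac nte_0\dd V^\circ$, and $e_0=O_t(qr^\lambda)$ by \eqref{e0} and (R2). This proves (iii).
\end{proof}

\section{Inverting the Laplacian}

The linear result is a bound on $\ddb\Delta_{\omega_t}^{-1}$ independent of $t$.

\begin{prop}\label{linear}
For all functions $u$ on $X$, we have $\norm{\ddb u}_{W_t}\leq C\norm{\Delta_{\omega_t}u}_{W_t}$.
\end{prop}

Lemma \ref{local} handles every scale below that of the fibres. At the fibre scale we use a Liouville theorem.

\subsection{Harmonic analysis for $X_y\times\C$}

\begin{lem}\label{liouville}
Let $X_y$ be any fibre, with the metric $\omega_y$. Let $u$ be a $C^2$ function on $X_y^{reg}\times\C_\zeta$ with $|u|\leq Cr^{2-\beta}$, where $\beta<2m$. If $\Delta u$ depends only on $\zeta$, then so does $u$.
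\end{lem}

\begin{proof}
The conical manifold $X_y^{reg}$ satisfies a Sobolev inequality \cite[\S2.1]{HS}. Hence its Friedrichs Laplacian has an orthonormal basis of eigenfunctions $\varphi_j$. The eigenvalues $-\kappa_j$ grow at least like a power of $j$, and $\sup|\varphi_j|$ is bounded by a polynomial in $\kappa_j$. Interior estimates give $|\dd\varphi_j|\leq C_j/r$.

Let $\kappa_j>0$. The function $a_j(\zeta)=\int u(\cdot,\zeta)\varphi_j$ is bounded. Integrate by parts against $\theta(r/\tau)\varphi_j$ times a test function of $\zeta$. The cutoff errors are $O(\tau^{2m-\beta})$, and $\int\varphi_j=0$. Letting $\tau\to0$ gives $\Delta a_j=\kappa_ja_j$ on $\C$. By the Fourier transform, $a_j=0$.

Test functions on $X_y^{reg}$ lie in the domain of every power of $\Delta$, so their eigenfunction expansions converge uniformly. The integrable function $u(\cdot,\zeta)$ thus annihilates all test functions of zero mean, and is constant.
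\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Proposition \ref{linear}]
Suppose instead that $t_j\to0$, $\norm{\ddb u_j}_{W_{t_j}}=1$ and $\norm{\Delta u_j}_{W_{t_j}}\to0$. Choose $x_j$ with $\norm{\ddb u_j}_{x_j}\geq W_{t_j}(x_j)/2$. We may assume that $y_j=\pi(x_j)\to y_\infty$. Put $\zeta=t_j^{-1/2}(y-y_j)$ and $T_R=\{|\zeta|<R\}\subset X$.

Divide $u_j$ and $W_{t_j}$ by $t_j^{\sigma(y_j)/2}$. As $\sigma$ is Lipschitz, the weight becomes $(1+o(1))\ell^{-b}$ on each $T_R$, where $b=\nu-\lambda\in(0,2m)$. By Propositions \ref{smoothing} and \ref{ansatz}, the tubes converge smoothly, away from the critical points, to the product $X_{y_\infty}^{reg}\times\C$.

Choose a holomorphic section of $\pi$ near $y_\infty$ avoiding the $U_p$. Let $\bar u_j(\zeta)$ be the restriction of $u_j$ to it. Because the section is holomorphic, $g_j=\partial_\zeta\partial_{\bar\zeta}\bar u_j$ is locally bounded in $C^{0,1/2}$.

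On the fibres we have $\omega_t|_{X_y}\leq C\omega_y$; for $r\leq\epsilon$ this holds because $w_i>1$. So the restriction of $\ddb u_j$ to a fibre in $T_R$ is $O(r^{-b})$. Fix $\max(b,2)<\beta<2m$. Lemma \ref{potential}(a) gives
\[
|u_j-\bar u_j|\leq Cr^{2-\beta}\quad\text{on }T_R\text{ for large }j,
\]
with $C$ independent of $R$. On singular fibres this follows by continuity.

By Schauder estimates, a subsequence of $u_j-\bar u_j$ converges in $C^2_{loc}$ to a function $u$, and $g_j\to g$ locally uniformly. Then $\Delta u$ is a nonzero constant times $g(\zeta)$, and $u$ vanishes on the section. Lemma \ref{liouville} gives $u=0$, and so $g=0$. Hence $\bar u_j=h_j+o(1)$ on $\{|\zeta|<1\}$, with $h_j$ harmonic. As $r^{2-\beta}$ is uniformly integrable,
\[
\norm{u_j-h_j}_{L^1(T_1,\omega_{t_j})}\to0 .
\]

Finally, repeat the proof of \eqref{absorb} for $u_j-h_j$ at $x_j$, now using Lemma \ref{local} on $(\C^n,\omega_{f,t_j})$ and Proposition \ref{ansatz}(i). For small $r_1$ the balls involved lie in $T_1$. Since $\ddb h_j=0$, we obtain
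\[
\tfrac12\leq\tfrac14+C\norm{\Delta u_j}_{W_{t_j}}+C\norm{u_j-h_j}_{L^1(T_1)},
\]
which is false for large $j$.
\end{proof}

\section{The collapsing Calabi-Yau metric}

\subsection{Perturbing the ansatz}

\begin{thm}\label{gluing}
Suppose that all critical points of $\pi$ are conical, and choose $\sigma$ and the rates as in section \ref{charts}. Then on all of $X$, for every $k\geq0$,
\[
|\nabla^k(\tilde\omega_t-\omega_t)|_{\omega_t}\leq C_k\,t^{\sigma/2}\ell^{\lambda-\nu-k}.
\]
\end{thm}

\begin{proof}
We have $\tilde\omega_t^n=(\frac nt+\int_X\omega_X^n)\dd V$. By Proposition \ref{ansatz} this is $(1+F)\omega_t^n$ with $F=O_t(W_t)$, and $\int F\omega_t^n=0$ because the two classes agree. Apply Proposition \ref{linear} and Lemma \ref{perturb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The weight $W_t$ is at most a constant times each of $\ell^\lambda$ and $q^\sigma=(\epsilon/\ell)^\nu$. So both estimates follow from Theorem \ref{gluing} and Proposition \ref{ansatz}(i),(ii). For the second, note that where $s\leq3q$, Proposition \ref{smoothing} and \eqref{Psi} give $|\omega_{SRF}-t^{-1}\dy-\hat\omega^\sharp|\leq Cq^\sigma$. For $\epsilon\leq r\leq2\epsilon$ it follows from uniform equivalence of the metrics.
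\end{proof}

\subsection{ADE points and nodes}

\begin{lem}\label{adapted}
Suppose that an isomorphism of germs $(X_0,p)\cong(V_0,0)$ takes $\omega_0$ to $\ddb(r^2+O(r^{2+\lambda}))$, with derivatives. Then $p$ is conical of rate $\min(\lambda,w_1,\dots,w_n)$.
\end{lem}

\begin{proof}
The embedding dimension is $n$, so the isomorphism extends to coordinates on $X$. In them $y=e^Lf$ with $L$ holomorphic, and we scale $f$ so that $L(0)=0$. In the new coordinates $e^{L/d}\cdot z$ we have $y=f$. This change multiplies $r$ by $|e^{L/d}|=1+O(r^{\min w_i})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ade}]
Here $\omega_0$ is an orbifold metric. In equivariant K\"ahler normal coordinates $x\in\C^2$ it has a potential $|x|^2+O(|x|^4)$. Klein's invariants embed $\C^2/\Gamma$ as the ADE hypersurface, with all $w_i\geq2$ and $d=2h$. By Lemma \ref{adapted}, every critical point is conical of rate $2$. Theorem \ref{main} now allows any $\sigma<2/h'$ and any $\lambda\leq2$ with $\lambda<\sigma(2h-1)$, and $\epsilon^\lambda=t^{\lambda/(4h-2)}$.
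\end{proof}

Now let $n\geq4$, let $[\omega_X]$ be rational, and suppose that $(X_0,p)$ is biholomorphic to a CY cone. By Hein-Sun \cite{HS} for nodes, and by Chiu-Sz\'ekelyhidi \cite{CS} in general, the biholomorphism can be chosen so that $\omega_0-\ddb r^2=O(r^\lambda)$, with derivatives, for some $\lambda>0$. Write this difference as $\ddb D$ with $D$ bounded. After slightly decreasing $\lambda$, separation of variables expresses $D$ as $O(r^{2+\lambda})$ plus homogeneous harmonic functions of lower degree. The latter are pluriharmonic because $\ddb D=O(r^\lambda)$, and can be dropped. So $p$ is conical by Lemma \ref{adapted}.

\begin{proof}[Proof of the estimate in Theorem \ref{lefschetz}]
The case $n=3$ is Theorem \ref{ade} with $h=h'=2$. Let $n\geq4$. The Stenzel cone has all weights equal to $w=\frac{n-1}{n-2}$, and $d=2w<2m$. We have $\lambda_n(\lambda_n+2n)=8w$, so $\lambda_n<w<d-1$. Taking $\sigma$ close to $1$, it suffices to show that a node has rate $\lambda_n$.

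The link is $SO(n)/SO(n-2)$. Its functions decompose under $O(n)\times SO(2)$ into spaces labelled by integers $a\geq b\geq0$ and $k$, with $|k|\leq a-b$ and $k\equiv a-b$ modulo $2$ \cite{Ge}. The Laplacian is a combination of the Casimir operator and the square of the Reeb field. Its eigenvalues are
\[
\Lambda=2w\big(a(a+n-2)+b(b+n-4)-k^2\big)+w^2k^2,
\]
where the factor $2w$ is fixed by the harmonicity of the $z_i$. The corresponding harmonic functions have degree $\kappa$ with $\kappa(\kappa+2n-4)=\Lambda$.

For $a\leq1$ we get $\kappa\leq2$, and for $a\geq3$ we get $\kappa\geq aw>2+\lambda_n$. The labels $(2,0,\pm2)$ give pluriharmonic functions. The label $(2,0,0)$ gives $\kappa=2+\lambda_n$, while $(2,1,\pm1)$ and $(2,2,0)$ give larger degrees. So every homogeneous harmonic function with degree in $(2,2+\lambda_n)$ is pluriharmonic.

Suppose that $p$ has rate $\lambda$. On $V_0$ we have $(\ddb(r^2+D))^m=e^{\re H}(\ddb r^2)^m$ with $\re H=O(r^w)$. Hence $\Delta D=O(r^{\min(w,2\lambda)})$. For any $\lambda'<\min(w,2\lambda)$, it follows that $D$ is $O(r^{2+\lambda'})$ plus finitely many homogeneous harmonic functions of degree greater than $2$. Dropping the pluriharmonic ones, we get the rate $\min(\lambda',\lambda_n)$. Finitely many repetitions give $\lambda_n$.
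\end{proof}

\begin{rmk}
For a Lefschetz fibration $\sigma$ can be taken constant. Theorem \ref{gluing} then gives $|\tilde\omega_t-\omega_t|\leq C\epsilon^{\lambda_n}$ on all of $X$, which for $n=3$ is $Ct^{1/3}$.
\end{rmk}

\subsection{Optimality of the exponent $1/3$}

Let $\pi$ be a Lefschetz K3 fibration, so that $\epsilon^2=t^{1/3}$. Write $g$ and $\tilde g_t$ for the Riemannian metrics of $\omega_f$ and $\tilde\omega_t$.

\begin{prop}\label{sharp}
Suppose that the orbifold metric $\omega_0$ has nonzero curvature at the node $p$. Then there is no sequence $t\to0$, with constants $a_t\to1$ and smooth embeddings $G_t$ of balls exhausting $\C^3$, such that $G_t(0)=p$ and $a_t\epsilon^{-2}G_t^*\tilde g_t=g+o(\epsilon^2)$ in $C^\infty_{loc}$.
\end{prop}

\begin{proof}
Suppose there is. By Theorem \ref{lefschetz}, along a subsequence
\[
g_t:=\epsilon^{-2}F_t^*\tilde g_t=g+\epsilon^2k+o(\epsilon^2).
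\]
Let $D_4$ be the part of $D$ of degree $4$. By Theorem \ref{gluing} and \eqref{beta}, on $\mathcal C=\{r\geq2,\ |y|\leq r\}$ the tensor $k$ corresponds to $(\ddb D_4)^\sharp+O(r^{2-\nu})$, with derivatives.

The maps $\phi_t=F_t^{-1}G_t$ satisfy $a_t\phi_t^*g_t=g+o(\epsilon^2)$, and subconverge to an isometry of $g$. Precompose them with isometries so as to minimise
\[
\tau_t=|a_t-1|+|\phi_t(0)|+|\dd\phi_t(0)-I| .
\]
Then $\tau_t\to0$. Integrating the transformation law for the Christoffel symbols along rays gives $\phi_t-\mathrm{id}=O(\tau_t+\epsilon^2)$ in $C^\infty_{loc}$.

We claim that $\tau_t=O(\epsilon^2)$. Otherwise, dividing by $\tau_t$ along a subsequence gives a nonzero pair $(Z,a)$ with $L_Zg+ag=0$. The curvature of $g$ is nonzero and tends to zero at infinity. Differentiating its squared norm along $Z$ at a maximum shows that $a=0$. So $Z$ is a Killing field, and precomposing with $\exp(-\tau_tZ)$ contradicts minimality.

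Dividing by $\epsilon^2$ instead, we obtain $k+L_Zg+ag=0$ for some $(Z,a)$. On $\mathcal C$ the curvature of $g$ is $O(r^{-2-\nu})$ by \eqref{scaled}, so
\[
|\nabla^2Z|\leq C|\nabla k|+C|\mathrm{Rm}||Z|\leq Cr+Cr^{-2-\nu}|Z| .
\]
Integrating along the rays of $V_0$ and then horizontally gives $|\nabla^jZ|=O(r^{3-j})$ on $\mathcal C$. We may therefore blow down. The tensor of $\ddb D_4$ is then a Lie derivative of the flat metric on an open subset of $\C\times\C^2/\mathbb Z_2$, so its linearised curvature vanishes. But this linearised curvature is the curvature of $\omega_0$ at $p$, a contradiction.
\end{proof}

To complete the proof of Theorem \ref{lefschetz} we give an example. Let $Q_1,Q_2,Q_3$ be general quadratic forms on $\mathbb P^3$ vanishing on the length two subscheme $x_1=x_2=x_3^2=0$ of an affine chart, and let $Q$ be a general quadratic form. Consider
\[
S_\tau=\{u^2=Q_1,\ v^2=Q_2,\ uv=Q_3+\tau Q\}\subset\mathbb P^5 .
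\]
By Bertini's theorem, $S_0$ is smooth away from the origin of the chart. Near the origin, eliminating $x_1,x_2$ expresses $\tau$ as a Morse function of $(u,v,x_3)$. So $S_\tau$ is a Lefschetz degeneration of K3 surfaces.

The involution $(u,v)\mapsto(-u,-v)$ has eight fixed points on $S_\tau$. Two of them lie on the $x_3$-axis, at $r\sim|\tau|^{1/4}$. Proposition \ref{smoothing} involves only the family over a disc, so it applies to the CY metrics on $S_\tau$ in the hyperplane class. After rescaling, they converge smoothly near these two points to the Eguchi-Hanson metric, whose curvature vanishes nowhere.

Fix a small $\tau\neq0$. The quotient of $S_\tau$ is the quartic $K_0:=Q_1Q_2-(Q_3+\tau Q)^2=0$. It has eight nodes, and its orbifold CY metric has nonzero curvature at two of them. For general quartic forms $K_1,K_2$, the hypersurface
\[
X=\{K_0+yK_1+y^2K_2=0\}\subset\mathbb P^1\times\mathbb P^3
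\]
is a smooth CY 3-fold with a Lefschetz K3 fibration. Proposition \ref{sharp} applies to it, for any K\"ahler class restricted from $\mathbb P^1\times\mathbb P^3$.

\subsection{Open directions}

For $n=3$ our results cover all canonical fibres and all K\"ahler classes. For $n\geq4$ we leave three points open.

First, we have not proved that $\lambda_n$ is optimal. One would need a nodal CY variety for which the term of degree $2+\lambda_n$ in $D$ does not vanish.

Secondly, rationality of $[\omega_X]$ enters only through \cite{HS,CS}. We expect that it can be removed using the local theory of Zhang \cite{Zh}.

Thirdly, an isolated canonical singularity need not be conical. For example, high $A_k$ singularities of the fibre have tangent cones with non-isolated singularities \cite{Sz1,CS}. Our ansatz does not apply to these, and the bubbles remain to be identified.

\end{document}
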